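\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label={\textnormal{(\arabic*)}}}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\RS}{\hat{\mathbb{C}}}
\newcommand{\abar}{\bar{a}}
\newcommand{\word}{\mathsf{w}}
\newcommand{\past}{\mathbf{x}}
\newcommand{\tttheta}{\underline{\boldsymbol{\theta}}}
\newcommand{\TheBiCpt}{\underline{\overline{\Theta}}}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\area}{area}

\title[Parameter bounds and universality]{Parameter bounds and universality for sector renormalization}
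\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the renormalization of neutral quadratic polynomials to complex rotation numbers, uniformly over all combinatorics. The return maps associated to a rational number $p/q$ satisfy a priori bounds on a parameter disk of radius comparable to $q^{-2}$. Combining this with the rigidity theorem of Dudko, Lim, and Lyubich, we obtain parameter universality along the whole main cardioid: the rescaled families of return maps and the rescaled satellite components of the Mandelbrot set have limits that depend only on the backward combinatorics. We also prove a two-sided inverse square law, with absolute constants, for the centers of the satellites of every hyperbolic component. The source of these results is a sharp inequality valid in all degrees: a repelling fixed point of a rational map with $N$ postcritical points has multiplier of modulus at least $1+c/N^2$, where $c>0$ is absolute.
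\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For real $\theta$, the quadratic polynomials
\[
    f_\theta(z) = e^{2\pi i \theta} z + z^2
\]
trace out the main cardioid of the Mandelbrot set. Their small-scale dynamics is governed by sector renormalization. Lim \cite{Lim26} described the combinatorics of this operation, Dudko and Lyubich \cite{DL22,DL26} proved a priori bounds for it, and the three authors together \cite{DLL} proved that its attractor is rigid.

These results concern real $\theta$, whereas applications to the Mandelbrot set require complex $\theta$. If $q$ is the return time at some renormalization level, then a change of size $q^{-2}$ in $\theta$ changes the renormalized rotation number by a definite amount. One therefore wants to follow the renormalization over a complex disk of radius comparable to $q^{-2}$. This has been done for periodic combinatorics \cite{DLS} and for high type \cite{IS,CS15}, as part of the hyperbolicity theory in those two regimes. We do it for all combinatorics, without using hyperbolicity. There are three steps:
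\begin{enumerate}
    \item[(I)] a lower bound for the multipliers of postcritically finite maps;
    \item[(II)] a priori bounds on parameter disks of the natural size;
    \item[(III)] universality of the rescaled families and satellite components.
\end{enumerate}

\subsection{A gap for multipliers}

Every cycle of a postcritically finite rational map is superattracting or repelling. Our first theorem says how repelling it has to be.

\begin{thmx}[Multiplier gap]
\label{main-gap}
There is an absolute constant $c_1>0$ with the following property. Let $f$ be a rational map of degree at least two with finite postcritical set $P$, and let $Z$ be a repelling cycle of $f$ with period $n$ and multiplier $\lambda$. Then
\[
    \log|\lambda| \;\geq\; c_1 \left( \frac{n}{\#(P\cup Z)} \right)^2 .
\]
\end{thmx}

The constant does not depend on the degree. Theorem \ref{main-bulbs} below shows that the estimate is sharp, up to the value of $c_1$, already for quadratic polynomials.

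\subsection{Uniform parameter bounds}

We use the coding of \cite{Lim26}. Every $\theta$ in $\Theta = (-\frac12,\frac12)\setminus\Q$ corresponds to a unique sequence of symbols $(\varepsilon_j,\abar_j) \in \{\pm1\}\times\{2,3,\ldots\}$, $j \geq 1$, by the rule
\[
    \theta = [x_1,x_2,\ldots]_- := \cfrac{1}{x_1 - \frac{1}{x_2 - \ldots}},
    \qquad
    x_j = \varepsilon_j \left( \abar_j + \frac{1+\varepsilon_j\varepsilon_{j+1}}{2} \right).
\]
A \emph{word} is an initial segment $\word = (x_1,\ldots,x_n)$, $n\geq1$, of such an expansion. We denote its last two convergents $p_{[n]}/q_{[n]}$ and $p_{[n-1]}/q_{[n-1]}$ by $p/q$ and $p'/q'$. Thus $1\leq q'<q$, and the $n$th sector renormalization is $f_\theta^q$ modulo $f_\theta^{q'}$.

For $\theta\in\C$, let $v_{-1}$ be the finite critical point of $f_\theta$, and let
\[
    v_k = v_k(\theta) := f_\theta^{k+1}(v_{-1}).
\]
Given a word $\word$, we rescale the parameter and the dynamical variable by
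\[
    \theta = \theta_\word(t) := \frac{p}{q} + \frac{t}{q^2},
    \qquad
    A(z) := \frac{z - v_0(\theta)}{v_{q'}(\theta) - v_0(\theta)},
\]
and consider the family of commuting pairs
\[
    \mathcal{F}_\word(t,z) := \left( A\circ f_\theta^{q}\circ A^{-1}(z),\; A\circ f_\theta^{q'}\circ A^{-1}(z) \right).
\]

\begin{thmx}[Parameter bounds]
\label{main-bounds}
There is an absolute constant $c_2>0$ such that the following holds.
\begin{enumerate}
    \item For every $N\geq 1$, the points $0,v_{-1},v_0,\ldots,v_N$ are pairwise distinct throughout the half-plane $\imag\theta > -c_2/N^2$.
    \item Let $\Pi := \{\imag t > -c_2/4\}$. For every compact set $L\subset\Pi$, there are constants $r,C>0$ such that
    \[
        |\mathcal{F}_\word(t,z)| \leq C \qquad \text{for all words } \word, \quad t\in L, \quad |z|\leq r.
    \]
\end{enumerate}
\end{thmx}

\subsection{Universality and satellite components}

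Let $\TheBiCpt$ be the space of bi-infinite symbol sequences in which $\abar_j=\infty$ is allowed. This is the natural extension of the parabolic compactification of \cite{Lim26}. A \emph{past} is the sequence of digits $\past = (x_j)_{j\leq0}$ of an element of $\TheBiCpt$; its entries lie in $\Z\cup\{\pm\infty\}$. We say that words $\word^\nu$ of lengths $n_\nu$ \emph{converge} to $\past$ if $n_\nu\to\infty$ and $x^\nu_{n_\nu+j}\to x_j$ for every $j\leq0$. Any sequence of words whose lengths tend to infinity has a convergent subsequence.

\begin{thmx}[Parameter universality]
\label{main-universality}
For every past $\past$, there is a holomorphic map $\mathcal{F}_\past$, defined on a neighborhood of $\Pi\times\{0\}$ in $\C^2$, such that
\[
    \word^\nu\to\past \qquad \Longrightarrow \qquad \mathcal{F}_{\word^\nu}\to\mathcal{F}_\past \quad \text{locally uniformly}.
\]
\end{thmx}

The rescaled parameter $t$ is also the right coordinate for the satellite components. For a reduced fraction $p/q$ with $q\geq2$, consider the hyperbolic component of period $q$ in the $\theta$-plane that is attached to the real line at $p/q$. For $\mu\in\D$, let $\theta_{p/q}(\mu)$ be the parameter in this component whose attracting cycle has multiplier $\mu$. This gives a univalent map
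\[
    \Psi_{p/q}:\D\to\C, \qquad \Psi_{p/q}(\mu) := q^2\left(\theta_{p/q}(\mu) - \frac pq\right).
\]
We write $\Psi_\word := \Psi_{p/q}$ when $p/q$ is the value of the word $\word$.

\begin{thmx}[Inverse square law]
\label{main-bulbs}
There is an absolute constant $c_3>0$ such that the following holds.
\begin{enumerate}
    \item Let $H$ be any hyperbolic component of the Mandelbrot set, and let $\lambda$ be the multiplier of its cycle, continued to the center of the $p/q$-satellite of $H$. Then, for a suitable branch of the logarithm,
    \[
        \frac{c_3}{q^2} \;\leq\; \log|\lambda| \;\leq\; \left| \log\lambda - 2\pi i\frac pq \right| \;\leq\; \frac{2}{q^2}.
    \]
    \item The family $\{\Psi_{p/q}\}$ is precompact in the space of univalent maps $\D\to\C$.
    \item For every past $\past$, there is a univalent map $\Psi_\past$ such that $\Psi_{\word^\nu}\to\Psi_\past$ locally uniformly whenever $\word^\nu\to\past$.
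\end{enumerate}
\end{thmx}

By (2), the $p/q$-component in the $\theta$-plane has conformal radius $\asymp q^{-2}$ about its center, with absolute constants. By (3), its normalized center, radius, and parametrization are asymptotically determined by the \emph{last} digits of $p/q$.

Theorems \ref{main-gap} and \ref{main-bounds} and items (1)--(2) of Theorem \ref{main-bulbs} use only classical results. Theorem \ref{main-universality} and item (3) also use the rigidity theorem of \cite{DLL}, in the form stated as Theorem \ref{thm:DLL}.

\subsection{Motivation and historical remarks}

\subsubsection{On sector renormalization}

McMullen \cite{McM98} established dynamical universality for periodic combinatorics, and \cite{DLL} extends it to all combinatorics, building on \cite{DL22,DL26,DLim}. On the parameter side, Dudko, Lyubich, and Selinger \cite{DLS} proved hyperbolicity at periodic combinatorics and deduced that the centers of satellite components approach the corresponding Siegel parameter at the rate $q^{-2}$. Corollary \ref{cor:scaling} gives this rate at every irrational. Inou and Shishikura \cite{IS} proved hyperbolicity in high type, and Cheraghi and Shishikura \cite{CS15} applied their theory to complex rotation numbers.

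A strategy for proving hyperbolicity of the full attractor is announced in \cite{DLL}. The families $\mathcal{F}_\past$ are the natural candidates for its local unstable manifolds. We do not prove hyperbolicity, and we obtain no rate of convergence. For real $\theta$, precompactness of the return maps is due to Dudko and Lyubich, who also control the return maps globally. The proof of Theorem \ref{main-bounds} is independent of their near-degenerate methods.

\subsubsection{On the size of satellites}

Mandelbrot observed that the $p/q$-satellite has size about $q^{-2}$. Guckenheimer and McGehee \cite{GM84} proved the infinitesimal form of this law by computing the derivative of the multiplier at the root. The upper bound in Theorem \ref{main-bulbs} (1) is an easy consequence of their formula. The new part is the lower bound, and it is this bound that gives compactness.

The Pommerenke--Levin--Yoccoz inequality \cite{Hub93} bounds the diameter of the entire $p/q$-limb by $O(q^{-1})$. Buff and Ch\'eritat \cite{BC04} used it to follow the bifurcating cycle over a parameter disk of radius $q^{-3}$. The conjectural bound $O(q^{-2})$ for limbs is known in a near-parabolic setting by work of Kapiamba \cite{Kap}. We do not settle that conjecture. Theorem \ref{main-bulbs} gives the matching lower bound, and it controls each satellite component only on compact sets of multipliers.

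\subsubsection{On the proof}

We cut the sphere into flat cylinders around the points of $Z$, using a Strebel differential. If $|\lambda|$ is very close to $1$, the pullbacks of the cylinders are almost extremal, so the inverse branches along $Z$ are almost isometries. They then send most arcs dual to the Strebel graph to arcs of the same kind. There are few such arcs, so one is periodic, and this contradicts expansion. The extremal estimate is the classical length-area argument \cite{Str84} with the remainder retained. A periodic arc is an obstruction of Levy type, and the counting is reminiscent of Penner's lower bound for pseudo-Anosov dilatations \cite{Pen91}.

Theorem \ref{main-gap} rules out critical orbit relations near the cardioid. The resulting holomorphic motion carries bounds from attracting parameters, where they are elementary, across the real axis. Universality then spreads from real to complex parameters by analytic continuation.

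\section{Multipliers of postcritically finite maps}

In this section we prove Theorem \ref{main-gap}. Fix $f$, $P$, $Z$, $n$, and $\lambda$ as in its statement, and denote
\[
    X := P\cup Z, \qquad m := \#X.
\]
The set $X$ is forward invariant and contains the critical values of every iterate of $f$. We have $m\geq3$. Indeed, $\#P\geq2$, and in case of equality $f$ is conjugate to $z^{\pm d}$, so that $P$ is disjoint from $Z$.

\subsection{The Strebel differential}

We use the following form of Strebel's theorem; see \cite[\S23]{Str84} or \cite{Loo95}. It applies to any finite set $X\subset\RS$ with at least three points and any non-empty subset $Z$.

\begin{theorem}[Strebel]
There are a meromorphic quadratic differential $\varphi$ on $\RS$ and a finite connected graph $\Gamma\subset\RS$ with the following properties.
\begin{enumerate}
    \item $\varphi$ is holomorphic off $X$, has double poles on $Z$, and has at most simple poles on $X\setminus Z$.
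    \item The vertices of $\Gamma$ are the points of $X\setminus Z$ and the zeros of $\varphi$. Vertices outside $X$ have valence at least three. The edges are horizontal segments.
    \item The complement $U := \RS\setminus\Gamma$ is a disjoint union of open disks $U_z\ni z$, $z\in Z$. Each $U_z\setminus\{z\}$ has a conformal coordinate $w\in\{\imag w>0\}/\Z$ in which $\varphi = dw^2$.
\end{enumerate}
\end{theorem}

We call the disks $U_z$ \emph{faces}, and we call $\imag w$ the \emph{height}. Lengths and areas refer to the flat metric of $\varphi$.

Let $e$ be an open edge of $\Gamma$, of length $\ell_e$. The vertical trajectories crossing $e$ sweep out an embedded strip $S_e\subset\RS\setminus X$. We fix a flat coordinate
\[
    S_e \cong \{0<\real w<\ell_e\}
\]
in which $e$ lies on the real axis, and denote the upper and lower halves by $S_e^\pm$. The strips are pairwise disjoint and cover the sphere up to a null set.

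An \emph{arc} will mean a path that has both endpoints in $Z$ and otherwise avoids $X$. Homotopies of arcs are taken through arcs. The midline of $S_e$, oriented downward, is an arc $\tau_e$. The arcs $\tau_e$ and their reverses are the \emph{dual arcs}.

\begin{lemma}
\label{lem:graph}
The graph $\Gamma$ has at most $3m$ edges, and $\sum_e \ell_e = n/2$. If a vertical line in a strip $S_e$ has both ends at the same point $z\in Z$, then its closure is a Jordan curve separating two points of $X\setminus\{z\}$.
\end{lemma}

\begin{proof}
Let $V$ and $E$ be the numbers of vertices and edges. We have $V-E+n=2$ and $2E\geq 3V-2(m-n)$, which give $E\leq 2m+n-6$. Each face has perimeter one and each edge has two sides, so $\sum_e\ell_e = n/2$.

The Jordan curve in question crosses $\Gamma$ exactly once. Hence each of its two sides contains a component of $\Gamma\setminus e$. If this component is a tree, it contains a vertex of valence one in $\Gamma$, which is a point of $X$. Otherwise it contains a circuit, and then that side contains a whole face and thus a point of $Z$.
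\end{proof}

\subsection{Lifting arcs}

The iterate $f^k$ permutes $Z$ and is locally injective at the points of $Z$. Hence an arc $\tau$ has a unique lift $\tau^{(k)}$ under $f^k$ that starts in $Z$. If this lift also ends in $Z$, it is again an arc. In that case, by homotopy lifting, every arc homotopic to $\tau$ lifts to an arc homotopic to $\tau^{(k)}$.

\begin{lemma}
\label{lem:no-periodic-arc}
If $\sigma$ is a dual arc and $k\geq1$, then $\sigma^{(k)}$ is not an arc homotopic to $\sigma$.
\end{lemma}

\begin{proof}
Otherwise, $\sigma^{(jk)}$ is an arc homotopic to $\sigma$ for all $j\geq1$. Since $\sigma$ avoids the superattracting cycles, these lifts eventually lie in any given neighborhood of the Julia set. On a suitable neighborhood, $f$ uniformly expands an orbifold metric \cite[\S19]{Mil06}, and the lifts have finite length in that metric. Hence their diameters tend to zero.

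It follows that both endpoints of $\sigma$ are the same point $z$. By Lemma \ref{lem:graph}, there are $a,b\in X\setminus\{z\}$ such that the loop $\sigma$ is essential in $\RS\setminus\{a,b\}$. This property is preserved by homotopies of arcs, and it fails for small loops at $z$. This is a contradiction.
\end{proof}

\subsection{An area inequality}

\begin{lemma}
\label{lem:variation}
Let $\gamma\subset\RS\setminus X$ be a smooth Jordan curve bounding a disk $D$ with $D\cap X=\{z\}$, where $z\in Z$. Then
\[
    \int_\gamma |\real\sqrt{\varphi}| \geq 1.
\]
\end{lemma}

\begin{proof}
Consider a vertical line in one of the strips. If exactly one of its ends is at $z$, it meets $\gamma$. If both ends are at $z$, then by Lemma \ref{lem:graph} it is not contained in $\overline{D}$, so it meets $\gamma$ at least twice. Integrating over all vertical lines, we find that the integral is at least the total width of the half-strips in $U_z$, which is $1$.
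\end{proof}

Fix $k\geq1$. The only possible critical value of $f^k$ in $U_z$ is $z$, and $f^k$ is locally injective on $Z$. Hence the branch of $f^{-k}$ that sends $z$ to a point of $Z$ extends univalently to $U_z$. Together, these branches form an injective holomorphic map
\[
    g_k:U\to\RS \qquad \text{with} \qquad g_k^{-1}(X)=Z.
\]
Write $g_k^*\varphi = a_k^2\,\varphi$, where $a_k$ is defined up to sign, and set
\[
    \delta_k := \min\{|a_k-1|,\,|a_k+1|\}.
\]
This function measures how far $g_k$ is from being a translation in flat coordinates.

\begin{proposition}
\label{prop:area}
For every $k\geq1$,
\[
    \int_U \delta_k^2\,|\varphi| + \area\big(\RS\setminus g_k(U)\big) \leq \frac{k\log|\lambda|}{2\pi}.
\]
\end{proposition}

\begin{proof}
Use $e^{2\pi i w}$ as a local coordinate at each point of $Z$. In these coordinates, the product of the derivatives of $g_k$ over $Z$ is $\lambda^{-k}$. Hence, near $z$, the map $g_k$ increases the height by $d_z+o(1)$, where
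\[
    \sum_{z\in Z} d_z = \frac{k\log|\lambda|}{2\pi} =: \Delta.
\]
Let $U(y)$ be the part of $U$ below height $y$, which has area $ny$. As $y\to\infty$, the complement of $g_k(U\setminus U(y))$ has area $ny+\Delta+o(1)$. This complement is the disjoint union of $g_k(U(y))$ and $\RS\setminus g_k(U)$. Therefore
\begin{equation}
\label{eqn:area}
    \int_{U(y)} \big(|a_k|^2-1\big)|\varphi| + \area\big(\RS\setminus g_k(U)\big) = \Delta+o(1).
\end{equation}
Now
\[
    \delta_k^2 = \big(|a_k|^2-1\big) - 2\big(|\real a_k|-1\big).
\]
Lemma \ref{lem:variation} applies to the image under $g_k$ of any horizontal circle in a face, and shows that $|\real a_k|$ has mean at least $1$ on that circle. Hence the integral of $\delta_k^2$ over $U(y)$ is at most the integral in \eqref{eqn:area}. It remains to let $y\to\infty$.
\end{proof}

\subsection{Edges with small defect}

We distribute the left side of Proposition \ref{prop:area} among the edges. The \emph{defect} of an edge $e$ at time $k$ is
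\[
    \eta(e,k) := \int_{S_e\cap U}\delta_k^2\,|\varphi| + \area\big(f^{-k}(S_e)\setminus g_k(U)\big).
\]
The strips are disjoint, and so are their preimages. Thus
\begin{equation}
\label{eqn:total-defect}
    \sum_e \eta(e,k) \leq \frac{k\log|\lambda|}{2\pi}.
\end{equation}

\begin{lemma}
\label{lem:good-edge}
There is an absolute constant $\eta_0>0$ such that if $\eta(e,k)\leq\eta_0\ell_e^2$, then $\tau_e^{(k)}$ is an arc homotopic to a dual arc.
\end{lemma}

\begin{proof}
The strip $S_e$ is simply connected and avoids $X$. Hence $g_k|_{S_e^+}$ extends to a univalent branch $G:S_e\to\RS\setminus X$ of $f^{-k}$, and $\tau_e^{(k)} = G\circ\tau_e$. The function
\[
    b := G^*\varphi/\varphi
\]
is holomorphic on $S_e$. Wherever $G=g_k$, we have $|b-1|\leq\delta_k(\delta_k+2)$. Rescale the flat coordinate so that the strip has width one. By the Cauchy--Schwarz inequality,
\begin{equation}
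\label{eqn:L1}
    \int_B |b-1| \leq \eta_0+2\sqrt{\eta_0}
\end{equation}
for every set $B\subset S_e$ of area at most one on which $G=g_k$ almost everywhere.

We first show that $G=g_k$ on $S_e^-$ if $\eta_0$ is small. Suppose not. Two different branches of $f^{-k}$ on $S_e^-$ agree nowhere, so $G(S_e^-)$ is disjoint from $g_k(U)$. Hence
\begin{equation}
\label{eqn:lost-half}
    \int_{S_e^-}|b| \leq \eta_0.
\end{equation}
Assume that there are holomorphic functions on the rectangle $(0,1)\times(-1,1)$ satisfying \eqref{eqn:L1} on the upper square and \eqref{eqn:lost-half} on the lower square, with $\eta_0$ arbitrarily small. They are bounded in $L^1$, so a subsequence converges locally uniformly. The limit equals $1$ on the upper square and $0$ on the lower square, which is impossible. This proves the claim, for an absolute $\eta_0$. In particular, $\tau_e^{(k)}$ ends in $Z$.

Now \eqref{eqn:L1} holds for every disk of radius $1/2$ centered on the midline. After decreasing $\eta_0$, the mean value property gives $|b-1|<1/2$ along $\tau_e$. Thus $\tau_e^{(k)}$ avoids the vertices of $\Gamma$ and is everywhere transverse to the horizontal foliation.

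Consequently, the height is strictly monotone along each piece of $\tau_e^{(k)}$ lying in a face. The arc starts at infinite height and descends. Since it also ends at infinite height, it must reach an open edge $e'$, which it crosses transversally. From then on its height increases, so it never meets $\Gamma$ again. Linear homotopies in the universal covers of the cylinders on the two sides of $e'$ deform it to $\tau_{e'}$ or to the reverse of $\tau_{e'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-gap}]
Fix an edge $e$. Suppose that $\tau_e^{(k)}$ and $\tau_e^{(l)}$, with $k<l$, are homotopic to the same dual arc $\sigma$. Then $\sigma^{(l-k)}$ is homotopic to $\tau_e^{(l)}$ and hence to $\sigma$, contrary to Lemma \ref{lem:no-periodic-arc}.

There are at most $6m$ dual arcs. By Lemma \ref{lem:good-edge}, the inequality $\eta(e,k)\leq\eta_0\ell_e^2$ therefore holds for at most $6m$ values of $k$. In particular,
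\[
    \sum_{k=1}^{12m}\eta(e,k) \geq 6m\,\eta_0\,\ell_e^2.
\]
By Lemma \ref{lem:graph} and the Cauchy--Schwarz inequality, $\sum_e\ell_e^2\geq n^2/(12m)$. Summing over $e$ and using \eqref{eqn:total-defect}, we obtain
\[
    (12m)^2\,\frac{\log|\lambda|}{2\pi} \geq \frac{\eta_0 n^2}{2}.
\]
The theorem follows with $c_1=\pi\eta_0/144$.
\end{proof}

\section{Parameter bounds}

We return to the family $f_\theta$. In this section we prove Theorem \ref{main-bounds} and the first two items of Theorem \ref{main-bulbs}.

\subsection{Holomorphic motions}

Set $c_2 := c_1/(32\pi)$ and
\[
    \mathbb{H}_N := \{\theta\in\C : \imag\theta>-c_2/N^2\}.
\]

\begin{proof}[Proof of Theorem \ref{main-bounds} (1)]
Suppose that two of the points $0,v_{-1},\ldots,v_N$ coincide. Then the postcritical set of $f_\theta$ is contained in $\{v_0,\ldots,v_N,0,\infty\}$, which has at most $4N$ elements. The fixed point $0$ has non-zero multiplier, so it is repelling. Theorem \ref{main-gap} gives $-2\pi\imag\theta\geq c_1/(4N)^2$, that is, $\theta\notin\mathbb{H}_N$.
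\end{proof}

\begin{proposition}
\label{prop:motion}
Let $\theta_*,\theta\in\mathbb{H}_N$ be at hyperbolic distance $d$. There are $e^d$-quasiconformal homeomorphisms $h_0,\ldots,h_N$ of $\C$ such that, for $0\leq k\leq N$,
\[
    f_\theta^k\circ h_k = h_0\circ f_{\theta_*}^k
    \qquad\text{and}\qquad
    h_k(v_j(\theta_*)) = v_j(\theta) \quad \text{for } 0\leq j\leq N-k.
\]
\end{proposition}

\begin{proof}
The points $v_0,\ldots,v_N$ move holomorphically over $\mathbb{H}_N$. By S{\l}odkowski's theorem \cite{Slo91}, this motion extends to a holomorphic motion $h_{0,\theta}$ of $\C$ based at $\theta_*$. Suppose that $h_{k,\theta}$ has been constructed for some $k<N$. Since $f_\theta(z) = v_0+(z-v_{-1})^2$, we set
\[
    h_{k+1,\theta}(z) := v_{-1}(\theta)+\sqrt{h_{k,\theta}(f_{\theta_*}(z))-v_0(\theta)}.
\]
For $z=v_{-1}(\theta_*)$ the radicand vanishes identically, and for any other $z$ it never vanishes. So there is a unique holomorphic branch that equals $z$ at $\theta_*$. This defines a holomorphic motion with $f_\theta\circ h_{k+1,\theta} = h_{k,\theta}\circ f_{\theta_*}$. By uniqueness of the branch, it sends $v_j(\theta_*)$ to $v_j(\theta)$ for $j\leq N-k-1$. The dilatation bound is the standard one for holomorphic motions of the plane.
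\end{proof}

As a first consequence, the critical point cannot escape quickly near the cardioid.

\begin{corollary}
There is an absolute constant $C$ such that $|v_N(\theta)|\leq C$ whenever $|\imag\theta|\leq c_2/(2N^2)$.
\end{corollary}

\begin{proof}
The function $v_N/v_{-1}$ omits $0$, $1$, and $\infty$ on $\mathbb{H}_N$. For real $\theta$, the critical orbit is bounded and hence stays in $\{|z|\leq2\}$, so this function has modulus at most $4$. Now apply Schottky's theorem.
\end{proof}

\subsection{Bounds for return maps}

We first prove the bounds at the attracting parameter $t=i$. Denote $\D_\rho := \{|u|<\rho\}$.

\begin{lemma}
\label{lem:attracting}
There are absolute constants $r,C>0$ such that $|\mathcal{F}_\word(i,z)|\leq C$ for all $|z|\leq r$ and all words $\word$ with $q>16$.
\end{lemma}

\begin{proof}
Let $\theta=\theta_\word(i)$, $f=f_\theta$, and $\lambda=e^{2\pi i\theta}$, so that $0<|\lambda|<1$. Let $\Phi$ be the Koenigs function on the basin of $0$, normalized by $\Phi(v_0)=1$. Its local inverse $\psi$ at $0$ extends univalently to the disk of radius $|\lambda|^{-1}$, and $\psi(\lambda^k)=v_k$ for $k\geq0$; see \cite[\S8]{Mil06}.

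The map $E(u) := e^{2\pi iu/q}$ is injective on $\D_8$. The set $E^{-1}(\lambda^\Z)$ is the lattice $q(\Z+\theta\Z)$. Since $pq'-p'q=\pm1$, this lattice has the basis
\[
    \omega := q(q\theta-p) = i, \qquad \omega' := q(q'\theta-p') = \pm1+i\,q'/q.
\]
Its non-zero vectors have modulus at least one, so $E(\D_8)$ contains at most $300$ points of $\lambda^\Z$. Moreover, $E(\omega)=\lambda^q$ and $E(\omega')=\lambda^{q'}$.

Let $W$ be the component of $\Phi^{-1}(E(\D_8))$ containing $v_0$. For large $T$, it is a component of the preimage under $f^T$ of the disk $\psi(\lambda^TE(\D_8))$, so it is a disk. If $f^j(W)$ contains the critical point, then $\lambda^{-1-j}\in E(\D_8)$. This happens for at most $300$ values of $j$. Therefore
\[
    u := E^{-1}\circ\Phi : W\to\D_8
\]
is a proper map of degree at most $2^{300}$, and $u(v_0)=0$. Let $W_\rho$ be the component of $u^{-1}(\D_\rho)$ containing $v_0$.

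The segments $[0,\omega]$ and $[0,\omega']$ lie in $\D_2$ and in the closed upper half-plane, where $|E|\leq1$. Their images under $\psi\circ E$ join $v_0$ to $v_q$ and to $v_{q'}$ within $W_2$. For $k\in\{q,q'\}$, the connected set $f^k(W_2)$ contains $v_k$ and is mapped by $\Phi$ into $E(\D_4)$. Hence
\begin{equation}
\label{eqn:nesting}
    f^q(W_2)\cup f^{q'}(W_2)\subset W_4.
\end{equation}

Let $\chi:(\D,0)\to(W,v_0)$ be a Riemann map. Then $(u\circ\chi)/8$ is a Blaschke product of bounded degree vanishing at $0$. It follows that $\chi^{-1}(W_4)\subset\D_\rho$ for an absolute $\rho<1$. By the Schwarz lemma, $\chi^{-1}(W_2)\supset\D_{1/4}$ and $|\chi^{-1}(v_{q'})|\geq1/8$. By the Koebe distortion theorem, the inner radius of $W_2$ about $v_0$ and the diameter of $W_4$ are both comparable to $|v_{q'}-v_0|$. The lemma now follows from \eqref{eqn:nesting}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-bounds} (2)]
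The map $\theta_\word$ sends $\Pi$ conformally onto $\mathbb{H}_{2q}$. In particular, $\mathcal{F}_\word$ is holomorphic on $\Pi\times\C$. Only finitely many words have $q\leq16$, so we may assume $q>16$.

Apply Proposition \ref{prop:motion} with $N=2q$, $\theta_*=\theta_\word(i)$, and $\theta=\theta_\word(t)$ for $t\in L$. Each of $h_0$, $h_{q'}$, and $h_q$ respects the points $v_0$ and $v_{q'}$. In the rescaled coordinates, these maps therefore fix $0$, $1$, and $\infty$, and their dilatation is bounded in terms of $L$ only. Such maps, together with their inverses, form a compact family. The identities
\[
    f_\theta^k = h_0\circ f_{\theta_*}^k\circ h_k^{-1}, \qquad k\in\{q,q'\},
\]
transfer the bound of Lemma \ref{lem:attracting} from $i$ to $t$.
\end{proof}

\subsection{Satellite components}
\label{ss:satellite}

Let $H$ be a hyperbolic component of period $n$. We parametrize its $p/q$-satellite by the multiplier $\mu\in\D$ of the attracting cycle of period $nq$. The cycle of $H$ continues holomorphically over the satellite and is repelling there. Denote its multiplier by $\lambda(\mu)$, and let
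\[
    \Lambda(\mu) := \log\lambda(\mu)-2\pi i\frac pq, \qquad F(\mu) := \frac{1}{q^2\Lambda(\mu)},
\]
where the branch is chosen so that $\Lambda\to0$ at the root $\mu=1$. Both functions have positive real part on $\D$.

The formula of Guckenheimer and McGehee \cite{GM84} states that
\begin{equation}
\label{eqn:GM}
    (1-\mu)F(\mu)\to1 \qquad \text{as } \mu\to1.
\end{equation}
Here is the reason. At the root, $q+1$ fixed points of the $nq$-th iterate merge. The sum of their holomorphic indices, $\frac{1}{1-\lambda^q}+\frac{q}{1-\mu}$, stays bounded, which gives \eqref{eqn:GM}.

By \eqref{eqn:GM}, the Herglotz measure of $F$ has an atom of mass $1/2$ at $1$. Hence
\begin{equation}
\label{eqn:herglotz}
    \real F(\mu) \geq \frac12\,\real\frac{1+\mu}{1-\mu} \qquad \text{for all } \mu\in\D.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main-bulbs} (1) and (2)]
By \eqref{eqn:herglotz}, $|F(0)|\geq1/2$, so $|\Lambda(0)|\leq2/q^2$. At the center, the postcritical set consists of $\infty$ and $nq$ finite points. Its union with the repelling cycle has $nq+n+1\leq2nq$ elements. Theorem \ref{main-gap} gives $\real\Lambda(0)\geq c_3/q^2$ with $c_3 := c_1/4$. This proves (1).

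Item (1) implies $|F(0)|\leq1/c_3$. Functions with positive real part that are bounded at $0$ form a locally bounded family. Every limit of the functions $F$ satisfies \eqref{eqn:herglotz}, so it is non-constant and has no zeros. For the main cardioid,
\begin{equation}
\label{eqn:Psi-F}
    \Psi_{p/q} = \frac{1}{2\pi i F}.
\end{equation}
Hence every sequence of maps $\Psi_{p/q}$ has a subsequence with a non-constant holomorphic limit. By Hurwitz's theorem, the limit is univalent. This proves (2).
\end{proof}

We will need one more property of the limits.

\begin{lemma}
\label{lem:segment}
If $\Psi$ is a limit of maps $\Psi_{p/q}$, then $\Psi(\D\setminus\{0\})$ contains a segment $\{-iy : 0<y<y_0\}$.
\end{lemma}

\begin{proof}
Define $F$ by \eqref{eqn:Psi-F} and regard it as a self-map of the right half-plane, in the variable $\xi=\frac{1+\mu}{1-\mu}$. By the Julia--Wolff--Carath\'eodory theorem, $F/\xi$ tends to a finite real limit $a$ as $\xi\to\infty$ non-tangentially, and $a\geq1/2$ by \eqref{eqn:herglotz}. For large $R>0$, Rouch\'e's theorem on the disk $|\xi-R|<R/2$ shows that $F$ takes the value $aR$ there. So $F(\D\setminus\{0\})$ contains all large positive numbers.
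\end{proof}

\section{Universality}

In this section we prove Theorem \ref{main-universality} and Theorem \ref{main-bulbs} (3).

\subsection{Real parameters}
\label{ss:real}

Let $\word=(x_1,\ldots,x_n)$ be a word, let $\varepsilon_n$ be the sign of $x_n$, and set
\[
    \kappa(\word) := \varepsilon_n\, q'/q.
\]
By \cite[\S3.1]{Lim26}, we have $pq'-p'q=\varepsilon_n$ and $|\kappa(\word)|<2/3$. The recurrence relations for the convergents give
\begin{equation}
\label{eqn:t-and-s}
    [x_1,\ldots,x_{n-1},x_n-s]_- = \frac{p-\varepsilon_n s p'}{q-\varepsilon_n s q'} = \theta_\word\left(\frac{s}{1-\kappa(\word)s}\right).
\end{equation}
In other words, $t$ is a M\"obius function of the renormalized rotation number $s$.

\begin{corollary}
\label{cor:scaling}
For every $\theta\in\Theta$ and every convergent $p/q=p_{[n]}/q_{[n]}$ of $\theta$ with $n\geq1$, we have $|\theta-\theta_{p/q}(0)|\asymp q^{-2}$, with absolute constants.
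\end{corollary}

\begin{proof}
By \eqref{eqn:t-and-s} with $|s|<1/2$, we have $|\theta-p/q|\leq q^{-2}$. Theorem \ref{main-bulbs} (1) bounds $|\theta_{p/q}(0)-p/q|$ from above and $|\imag\theta_{p/q}(0)|$ from below by constant multiples of $q^{-2}$.
\end{proof}

\begin{lemma}
\label{lem:kappa}
If $\word^\nu\to\past$, then $\kappa(\word^\nu)$ has a limit $\kappa(\past)$ that depends only on $\past$.
\end{lemma}

\begin{proof}
The recurrence relation for $q_{[n]}$ reads
\[
    \kappa(x_1,\ldots,x_n) = \frac{1}{x_n-\kappa(x_1,\ldots,x_{n-1})}.
\]
Thus, appending the same digit to two words multiplies the difference of their values of $\kappa$ by a factor of modulus at most $4/9$. This proves the lemma when all digits of $\past$ are finite. Otherwise, truncate $\word^\nu$ after the position of the last infinite digit of $\past$. The value of $\kappa$ on the truncated word tends to $0$, and only a fixed finite string of digits remains to be appended.
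\end{proof}

Fix a past $\past$. Let $\Sigma$ be the set of $s\in\Theta$ whose sign is opposite to that of $x_0$, and let
\[
    t(s) := \frac{s}{1-\kappa(\past)s}, \qquad s\in\Sigma.
\]
The points $t(s)$ are dense in a real interval.

Suppose that $\word^\nu\to\past$ and $s\in\Sigma$. For large $\nu$, the digits of $\word^\nu$ followed by those of $s$ form the expansion of an irrational $\theta^\nu(s)\in\Theta$. Indeed, the sign condition gives $\abar_{n_\nu}=|x^\nu_{n_\nu}|\geq2$, and all the other symbols are unchanged. We record two facts.
\begin{enumerate}[label=\textnormal{(\alph*)}]
    \item By \eqref{eqn:t-and-s} and Lemma \ref{lem:kappa}, $\theta^\nu(s)=\theta_{\word^\nu}(t_\nu)$ with $t_\nu\to t(s)$.
    \item The symbol sequence of $\theta^\nu(s)$, shifted by $n_\nu$, converges to an element of $\TheBiCpt$ that depends only on $\past$ and $s$.
\end{enumerate}

\subsection{Rigidity of neutral cascades}

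By the bounds of Dudko and Lyubich \cite{DL22,DL26}, the return maps of neutral quadratic polynomials, rescaled about the critical value, form a precompact family. Their limits are the neutral cascades. By \cite[Theorem on the affine rigidity of neutral cascades]{DLL}, two neutral cascades with the same combinatorics in $\TheBiCpt$ are affinely conjugate. Once the affine freedom is removed by a normalization, these two results give the following statement, which is all that we use from those papers.

\begin{theorem}[\cite{DL22,DL26,DLL}]
\label{thm:DLL}
Let $\theta^\nu\in\Theta$ and $n_\nu\to\infty$. Suppose that the symbol sequence of $\theta^\nu$, shifted by $n_\nu$, converges coordinatewise to $\tttheta\in\TheBiCpt$. Let $A_\nu$ be the affine map sending the points $v_0$ and $v_{q_{[n_\nu-1]}}$ of $f_{\theta^\nu}$ to $0$ and $1$. Then, for $j\in\{-1,0\}$ and $k\geq1$, the maps
\[
    A_\nu\circ f_{\theta^\nu}^{\,k q_{[n_\nu+j]}}\circ A_\nu^{-1}
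\]
converge near $0$ to a holomorphic germ that depends only on $\tttheta$, $j$, and $k$.
\end{theorem}

\subsection{Universal families}

\begin{proof}[Proof of Theorem \ref{main-universality}]
By Theorem \ref{main-bounds}, the maps $\mathcal{F}_\word$ are locally uniformly bounded on a fixed neighborhood of $\Pi\times\{0\}$, whose slices $t=\mathrm{const}$ we may take to be disks about $0$. Let $\mathcal{F}$ and $\tilde{\mathcal{F}}$ be limits along two sequences of words that converge to $\past$. It suffices to show that $\mathcal{F}=\tilde{\mathcal{F}}$.

Let $s\in\Sigma$. By (a), (b), and Theorem \ref{thm:DLL} with $k=1$, the germs of $\mathcal{F}(t(s),\cdot)$ and $\tilde{\mathcal{F}}(t(s),\cdot)$ at $0$ coincide. Each Taylor coefficient of $\mathcal{F}-\tilde{\mathcal{F}}$ at $z=0$ is thus a holomorphic function on $\Pi$ that vanishes on a dense subset of a real interval. Hence it vanishes identically.
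\end{proof}

\subsection{Universal satellite components}

A satellite component is not contained in the half-plane $\Pi$, so one more argument is needed. We will continue the rescaled critical orbit analytically into the component and read off the multiplier from it.

\begin{proof}[Proof of Theorem \ref{main-bulbs} (3)]
For a word $\word$ and $k\geq2$, consider the function
\[
    y_{\word,k}(t) := \frac{v_{kq}(\theta)-v_0(\theta)}{v_q(\theta)-v_0(\theta)}, \qquad \theta=\theta_\word(t).
\]
By Theorem \ref{main-bounds} (1), it omits $0$, $1$, and $\infty$ on the half-plane
\[
    \Pi_k := \{\imag t>-c_2/k^2\}.
\]
Denote $\D^* := \D\setminus\{0\}$. The function also omits these three values on $\Psi_\word(\D^*)$, because the center is the only postcritically finite parameter in a hyperbolic component.

Suppose that $\word^\nu\to\past$ and $\Psi_{\word^\nu}\to\Psi$. Every compact subset of $\Psi(\D^*)$ lies in $\Psi_{\word^\nu}(\D^*)$ for large $\nu$. The open set $\Pi_k\cup\Psi(\D^*)$ is connected by Lemma \ref{lem:segment}. By Montel's theorem, we may pass to a subsequence along which, for every $k$, the functions $y_{\word^\nu,k}$ converge on this set to a limit $y_k$.

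\medskip
\noindent\underline{Claim 1:} The limit $y_k$ is finite, and its restriction to $\Pi_k$ depends only on $\past$.

Let $s\in\Sigma$. Apply Theorem \ref{thm:DLL} to $\theta^\nu(s)$ at level $n_\nu+1$, with $j=-1$, and evaluate at $0$. By (a) and (b), the value $y_k(t(s))$ is finite and depends only on $\past$, $s$, and $k$. So $y_k$ is holomorphic, and the claim follows from the identity theorem.

\medskip
\noindent\underline{Claim 2:} For $t\in\Psi(\D^*)$, the points $y_k(t)$ are distinct and
\begin{equation}
\label{eqn:multiplier}
    \Psi^{-1}(t) = \lim_{k\to\infty}\frac{y_{k+1}(t)-y_k(t)}{y_k(t)-y_{k-1}(t)}.
\end{equation}

Let $\mu=\Psi^{-1}(t)$ and $\mu_\nu=\Psi_{\word^\nu}^{-1}(t)$, so that $\mu_\nu\to\mu\neq0$. At the parameter $\theta_{\word^\nu}(t)$, the first return map to the Fatou component containing $v_0$ has degree two. A Riemann map $\chi_\nu$ from $\D$ onto this component conjugates the Blaschke product
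\[
    B_{\mu_\nu}(\zeta) = \zeta\,\frac{\zeta+\mu_\nu}{1+\bar\mu_\nu\zeta}
\]
to the return map, and it sends the critical value to $v_0$. Postcompose $\chi_\nu$ with an affine map so that it fixes $0$ with derivative $1$. Along a subsequence, the resulting maps converge to a univalent map $\chi$.

Let $\zeta_0,\zeta_1,\ldots$ be the orbit of the critical value of $B_\mu$ in $\D$. Since $\mu\neq0$, these points are distinct and tend to $0$. Passing to the limit, we get
\[
    y_k(t) = \frac{\chi(\zeta_k)-\chi(\zeta_0)}{\chi(\zeta_1)-\chi(\zeta_0)} \qquad \text{for all } k\geq2.
\]
As $\chi'(0)\neq0$, the quotient in \eqref{eqn:multiplier} tends to $B_\mu'(0)=\mu$. This proves Claim 2.

\medskip
Now let $\tilde\Psi$ and $\tilde y_k$ be obtained in the same way from another sequence of words converging to $\past$. By Lemma \ref{lem:segment}, some component $V$ of $\Psi(\D^*)\cap\tilde\Psi(\D^*)$ contains a segment $\{-iy : 0<y<y_0\}$. Hence $V$ meets $\Pi_k$ for every $k$. By Claim 1 and analytic continuation, $y_k=\tilde y_k$ on $V$ for all $k$. By Claim 2, $\Psi^{-1}=\tilde\Psi^{-1}$ on $V$, and so $\Psi=\tilde\Psi$.

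Thus all subsequential limits associated to $\past$ are the same map $\Psi_\past$. Together with the precompactness in Theorem \ref{main-bulbs} (2), this completes the proof.
\end{proof}

\end{document}
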